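\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{clm}[thm]{Claim}
\newenvironment{clmproof}{\begin{proof}[Proof of Claim]}{\end{proof}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\emptyset}{\varnothing}

\title{Induced Erd\H{o}s--P\'osa, induced Menger, and dominated separators up to a polylogarithmic factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove three conjectures on packing and covering by closed neighborhoods, each with a polylogarithmic bound in place of the conjectured constant. Let $G$ be an $n$-vertex graph, and fix a planar graph $H$ and an integer $k$. First, either $G$ contains $k$ pairwise anticomplete induced minor models of $H$, or $\log^{O(1)}n$ closed neighborhoods meet all induced minor models of $H$. Second, if $G$ excludes $H$ as an induced minor, then $G$ has a balanced separator consisting of $\log^{O(1)}n$ closed neighborhoods. This is the Gartland--Lokshtanov conjecture up to a polylogarithmic factor. Third, for all $S,T\subseteq V(G)$, either $G$ contains $k$ pairwise anticomplete paths from $S$ to $T$, or $\log^{O(1)}n$ closed neighborhoods meet all such paths. No sparsity assumption is made on $G$, and the balls have radius $1$, which is best possible.
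\end{abstract}

\section{Introduction}

By the theorem of Erd\H{o}s and P\'osa~\cite{EP}, a graph without $k$ disjoint cycles can be turned into a forest by deleting a number of vertices that depends only on $k$. Robertson and Seymour~\cite{RS} extended this from cycles to minor models of any planar graph. Their proof goes through the grid theorem, which provides small separators in graphs excluding a planar minor, and the grid theorem in turn relies on Menger's theorem. We study these three results when the objects being packed must be non-adjacent as well as disjoint.

\subsection{Induced Erd\H{o}s--P\'osa Property of Planar Induced Minors}

Write $B_G(X,r)$ for the ball of radius $r$ around a set $X$ of vertices, and $N[X]$ for $B_G(X,1)$. Our starting point is a theorem of Chudnovsky, Dujmovi\'c, Joret, Kaul, Micek, Morin, and Scott.

\begin{thm}[\cite{source}]\label{thm:source}
For all $k,d\ge1$ and $\ell\ge3$, every graph $G$ has either $k$ cycles of length at least $\ell$ at pairwise distance greater than $d$, or a set $X$ of $O(\ell k\log k)$ vertices such that $B_G(X,O(d))$ meets every cycle of length at least $\ell$.
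\end{thm}

They also show that the radius cannot be less than $d$. The strongest statement one can hope for when $d=1$ therefore uses closed neighborhoods, and it is called the \emph{induced Erd\H{o}s--P\'osa property}. Here the packed objects are pairwise \emph{anticomplete}: they are disjoint and no edge joins two of them.

A graph $H$ is an \emph{induced minor} of $G$ if it can be obtained by deleting vertices and contracting edges. Thus $G$ has $k$ pairwise anticomplete induced minor models of $H$ exactly when $kH$, the disjoint union of $k$ copies of $H$, is an induced minor of $G$. Strengthening a conjecture of Ahn, Gollin, Huynh, and Kwon~\cite{AGHK}, Czy\.zewska, Masa\v{r}\'ik, Pilipczuk, Reinald, and Rz\k{a}\.zewski proposed the following.

\begin{conj}[\cite{CMPRR}]\label{conj:EP}
For every planar graph $H$ and every $k$ there exists $c$ such that every graph $G$ without $kH$ as an induced minor has a set $X$ of at most $c$ vertices for which $H$ is not an induced minor of $G-N[X]$.
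\end{conj}

They proved this for cycles and for thetas. Chudnovsky, Reinald, and Thomass\'e~\cite{CRT} proved the version in which the objects are ordinary minor models. For long induced cycles, a far-apart version with balls of larger radius was obtained in~\cite{ABBD}. Our first result applies to every planar graph.

\begin{thm}\label{thm:EP}
For every planar graph $H$ and every $k\ge1$ there exists $c$ such that every graph $G$ with $n\ge2$ vertices either has $kH$ as an induced minor, or has a set $X$ of at most $c(\log n)^c$ vertices for which $H$ is not an induced minor of $G-N[X]$.
\end{thm}

\subsection{Coarse Motivations}

Theorem~\ref{thm:source} belongs to coarse graph theory~\cite{GP}, where both ingredients of the Robertson--Seymour argument are unavailable. The coarse Menger conjecture fails for paths at distance at least $3$~\cite{NSS}, and the coarse grid conjecture fails too~\cite{AD}. Their counterparts for anticomplete sets and closed neighborhoods have remained open; see~\cite{BC,CRT,CMPR} for recent accounts.

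Given nonnegative weights on $V(G)$, a set $U\subseteq V(G)$ is a \emph{balanced separator} if each component of $G-U$ carries at most half of the total weight. An \emph{$(S,T)$-path} is a path, possibly with a single vertex, that has one end in $S$ and the other in $T$.

\begin{conj}[Gartland and Lokshtanov~\cite{Gartland}]\label{conj:GL}
For every planar graph $H$ there exists $c$ such that every vertex-weighted graph without $H$ as an induced minor has a balanced separator $N[X]$ with $|X|\le c$.
\end{conj}

\begin{conj}[Induced Menger conjecture; see~\cite{CRT,HJ}]\label{conj:Menger}
For every $k$ there exists $c$ such that for every graph $G$ and all $S,T\subseteq V(G)$, either $G$ has $k$ pairwise anticomplete $(S,T)$-paths, or $N[X]$ meets every $(S,T)$-path for some $X$ with $|X|\le c$.
\end{conj}

Conjecture~\ref{conj:GL} is known for a few families of graphs $H$, including wheels~\cite{CGKM} and disjoint unions of thetas~\cite{CMPRR}. For general $H$, Filtser, Karol, Le, and Lehner~\cite{FKLL} give separators made of $\widetilde O(\sqrt n)$ stars. When a biclique is also excluded as an induced minor, Chudnovsky, Codsi, E~S, and Lokshtanov~\cite{CCEL} obtain polylogarithmically many balls, but of logarithmic radius. Conjecture~\ref{conj:Menger} is known for graphs of bounded degree and for graphs excluding a topological minor~\cite{GKL,HNST}. For $k=2$, one ball of a larger constant radius suffices in all graphs~\cite{AHJKW,GP}.

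The next two theorems are our main results.

\begin{thm}\label{thm:GL}
For every planar graph $H$ there exists $c$ such that every vertex-weighted graph with $n\ge2$ vertices and without $H$ as an induced minor has a balanced separator $N[X]$ with $|X|\le c(\log n)^c$.
\end{thm}

\begin{thm}\label{thm:Menger}
For every $k\ge1$ there exists $c$ such that for every graph $G$ with $n\ge2$ vertices and all $S,T\subseteq V(G)$, either $G$ has $k$ pairwise anticomplete $(S,T)$-paths, or there is a set $X$ of at most $c(\log n)^c$ vertices such that $N[X]$ meets every $(S,T)$-path.
\end{thm}

Theorem~\ref{thm:GL} implies Theorem~\ref{thm:EP}, as well as the following grid theorem for induced minors.

\begin{cor}\label{cor:td}
For every planar graph $H$ there exists $c$ such that every graph with $n\ge2$ vertices and without $H$ as an induced minor has a tree-decomposition in which each bag is covered by at most $c(\log n)^c$ closed neighborhoods.
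\end{cor}

In particular, such a graph of maximum degree $\Delta$ has treewidth at most $\Delta\log^{O(1)}n$. This complements the recent bound $\Delta^{O(1)}$ of Hickingbotham, Illingworth, Micek, and Walczak~\cite{HIMW}.

Complete graphs show that the radius cannot be lowered to $0$ in these results, and grids show that Theorem~\ref{thm:GL} fails for every non-planar $H$. We do not remove the dependence on $n$, so Conjectures~\ref{conj:EP}, \ref{conj:GL}, and~\ref{conj:Menger} remain open as stated. We have not tried to optimize the exponents.

Here is an outline of the proof. As in~\cite{CCEL}, the aim is to reach an induced subgraph of small degree that is still well connected. The difficulty with radius $1$ is that a ball of radius $2$ may separate the graph even though no small collection of neighborhoods does. One therefore cannot afford to contract such balls. Moreover, a newly chosen path may contain a vertex adjacent to all the earlier paths.

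We deal with this by a pruning lemma (Lemma~\ref{lem:prune}). Suppose that a set $B$ has few components and that no vertex has many neighbors in $B$; a shortest path is an example. The lemma deletes neighbors of $B$ until at most one remains for each vertex of $B$, while preserving the property that few neighborhoods cannot separate $S$ from $T$. It works because $B$ itself can be used for rerouting, so that a path breaks into pieces that each use only two neighbors of $B$. There are only quadratically many such pairs, and we select among them by linear programming. We alternate pruning with an augmentation step, which adds at most one shortest path in each component of the unused part of the graph, as in the pursuit strategy of Andreae~\cite{Andreae}. After a bounded number of rounds we have many disjoint $(S,T)$-paths whose union induces a graph of maximum degree at most $15$. Theorem~\ref{thm:Menger} follows.

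For Theorem~\ref{thm:GL}, the same procedure shows that every shortest path can be cut off from most of the weight by few neighborhoods. Anticomplete paths can then be chosen greedily, and it remains to find branch sets for them to join. Lemmas~\ref{lem:core} and~\ref{lem:ports} provide connected sets with many private exits, which cannot all be blocked by few neighborhoods.

Section~\ref{sec:tools} states the known results that we use, and Section~\ref{sec:proof} contains the proofs.

\section{Tools}\label{sec:tools}

We need the bounded-degree cases of Conjectures~\ref{conj:GL} and~\ref{conj:Menger}. The first is stated in~\cite{Korhonen} for grids, which is equivalent because every planar graph is an induced minor of a grid.

\begin{thm}[Korhonen~\cite{Korhonen}]\label{thm:korhonen}
For every planar graph $H$ and every $\Delta$, the graphs of maximum degree at most $\Delta$ without $H$ as an induced minor have bounded treewidth.
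\end{thm}

\begin{thm}[\cite{GKL,HNST}]\label{thm:bdMenger}
For all $\Delta$ and $k$ there exists $w$ such that every graph of maximum degree at most $\Delta$ with $w$ disjoint $(S,T)$-paths has $k$ pairwise anticomplete $(S,T)$-paths.
\end{thm}

We also use Menger's theorem, linear programming duality, and two further standard facts. The first is the bramble bound~\cite{ST}: if a graph has a family of pairwise intersecting connected sets that cannot be hit by fewer than $w$ vertices, then its treewidth is at least $w-1$. The second is the Chernoff bound: a sum of independent indicator variables with mean $m$ is at most $m/2$ with probability at most $e^{-m/8}$, and is at least $R$ with probability at most $2^{-R}$ whenever $R\ge6m$.

\section{Proof of the Main Results}\label{sec:proof}

Graphs are finite and simple, the graphs $H$ are non-null, and logarithms have base $2$. Let $[k]=\{1,\dots,k\}$ and $N(X)=N[X]\setminus X$. A \emph{geodesic} is a shortest path between its two ends.

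A \emph{demand} is a pair $(S,T)$ of sets of vertices. It is \emph{$k$-wide} in a graph $G$ if $G-N[X]$ has an $(S,T)$-path for every $X\subseteq V(G)$ with $|X|\le k$. When we pass to an induced subgraph, $S$ and $T$ are intersected with its vertex set.

\begin{lem}\label{lem:prune}
Let $K\ge2^{12}$ be an integer, let $G$ be a graph with at most $2^K$ vertices, and let $\mathcal D$ be a set of at most $K$ demands, each $K^{10}$-wide in $G$. Let $B\subseteq V(G)$ be such that $G[B]$ has at most $K$ components and every vertex of $G$ has at most $15$ neighbors in $B$. For each $z\in N(B)$, let $\rho(z)$ be a neighbor of $z$ in $B$. Then there exists $Z\subseteq N(B)$ such that $\rho$ is injective on $Z$ and every demand in $\mathcal D$ is $K$-wide in $G-(N(B)\setminus Z)$.
\end{lem}

\begin{proof}
Fix $(S,T)\in\mathcal D$ for now. Obtain $G^+$ from $G$ by adding a vertex $s$ with neighborhood $S$ and a vertex $t$ with neighborhood $T$. The notation $N[\cdot]$ always refers to $G$. Let $B^+=B\cup\{s,t\}$ and $D=N[B]\cup\{s,t\}$, and put $\rho(b)=b$ for $b\in B^+$.

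A \emph{link} is an unordered pair $uv$ of vertices of $D$ with $\rho(u)\ne\rho(v)$, and its \emph{anchors} are $\rho(u)$ and $\rho(v)$. Every link other than $st$ has an anchor in $B$. The link $uv$ \emph{survives} a set $X\subseteq V(G)$ if $G^+-N[X]$ has a path from $u$ to $v$ with no inner vertex in $D$.

A \emph{test} is a pair $(X,A)$ such that
\begin{itemize}[noitemsep]
\item $X\subseteq V(G)$, $|X|\le K$, and $st$ does not survive $X$;
\item $s\in A\subseteq B^+\setminus\{t\}$;
\item every edge of $G[B]$ with exactly one end in $A$ has an end in $N[X]$.
\end{itemize}
A link \emph{passes} this test if it survives $X$, neither of its anchors is in $N[X]$, and exactly one of its anchors is in $A$.

For every test we have $|N[X]\cap B|\le16K$, so at most $240K\le K^2$ edges of $G[B]$ have an end in $N[X]$. The set $A$ is determined by which of these edges have exactly one end in $A$, together with one bit for each component of $G[B]$. Hence there are at most $(2^K+1)^K2^{K^2}2^K\le2^{3K^2}$ tests.

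\begin{clm}\label{clm:LP}
There are nonnegative weights on the links such that the links with any given anchor $b\in B$ have total weight at most $1$, and the links passing any given test have total weight at least $K^6$.
\end{clm}

\begin{clmproof}
Suppose not. By linear programming duality, there are a random test $(X,A)$ and a function $\lambda\colon B^+\to\mathbb R_{\ge0}$, with $\lambda(s)=\lambda(t)=0$ and $\sum_b\lambda(b)<K^6$, such that each link with anchors $a,b$ passes $(X,A)$ with probability at most $\lambda(a)+\lambda(b)$. We use a random threshold to turn these into a set that contradicts the wideness of $(S,T)$.

Put $\omega(s)=\omega(t)=0$, and for $b\in B$ put
\[
\omega(b)=\lambda(b)+\Pr[b\in N[X]]+2^{-K}.
\]
Then $\sum_b\omega(b)\le K^6+16K+1\le2K^6$. Say that $A$ \emph{splits} a set if it contains some but not all of its elements. For $a,b\in B^+$, let
\[
\varphi(a)=\Pr[a\in A]\qquad\text{and}\qquad d(a,b)=\Pr[A\text{ splits }\{a,b\}].
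\]
Thus $\varphi(s)=1$, $\varphi(t)=0$, and $|\varphi(a)-\varphi(b)|\le d(a,b)$.

A link with anchors $a,b$ is \emph{short} if $d(a,b)\le2\omega(a)+2\omega(b)$, and \emph{long} otherwise. A long link satisfies
\begin{equation}\label{eq:long}
\Pr[A\text{ splits }\{a,b\}\text{ and the link does not survive }X]\ge d(a,b)-\omega(a)-\omega(b)\ge\tfrac12d(a,b).
\end{equation}
It also satisfies $d(a,b)>2^{-K}$. Its \emph{scale} is the unique $\delta\in\{2^{-1},\dots,2^{-K}\}$ with $\delta<d(a,b)\le2\delta$.

Give each edge $ab$ of $G[B]$ the length $d(a,b)$. Since $A$ always splits at most $K^2$ edges, the total length is at most $K^2$. In each component of $G[B]$, take a walk that visits every vertex and uses each edge at most twice. For each scale $\delta$, cut these walks greedily into maximal subwalks of length at most $\delta$, omitting the edge between consecutive subwalks. The vertex sets of these subwalks, along with $\{s\}$ and $\{t\}$, are the \emph{$\delta$-cells}. They cover $B^+$, and there are at most $K+2+2K^2/\delta\le3K^2/\delta$ of them. Each $\delta$-cell is split by $A$ with probability at most $\delta$, so $\varphi$ varies by at most $\delta$ on it.

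Choose $\theta\in(0,1)$ uniformly at random. A $\delta$-cell is \emph{active} if it contains a vertex $a$ with $|\varphi(a)-\theta|\le2\delta$, which happens with probability at most $5\delta$. The expected number of active cells over all scales is therefore at most $15K^3$. The set
\[
X_0=\{b\in B:|\varphi(b)-\theta|\le4\omega(b)\}
\]
has expected size at most $16K^6$. By Markov's inequality, we can fix $\theta$ so that at most $45K^3$ cells are active and $|X_0|\le48K^6$.

Let $C,C'$ be active $\delta$-cells, possibly equal. Let $\mathcal L$ be the set of long links of scale $\delta$ with one anchor in $C$ and the other in $C'$, and suppose that $\mathcal L\ne\emptyset$. If $A$ splits $C\cup C'$, then it splits $C$, or $C'$, or the pair of anchors of a fixed link in $\mathcal L$. So $A$ splits $C\cup C'$ with probability at most $4\delta$. By~\eqref{eq:long}, conditioned on this event, each link in $\mathcal L$ fails to survive $X$ with probability at least $1/8$. Draw $16K$ independent tests from this conditional distribution. The expected number of links in $\mathcal L$ that survive each of their sets $X$ is at most $(2^K+2)^2e^{-2K}<1$. Hence there is a set of at most $16K^2$ vertices that no link in $\mathcal L$ survives.

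Let $X^*$ be the union of $X_0$ and one such set for each choice of $\delta,C,C'$. Then
\[
|X^*|\le48K^6+(45K^3)^2\cdot16K^2\le K^{10},
\]
so $G^+-N[X^*]$ has a path from $s$ to $t$. List the vertices of $D$ in their order along this path. Some two consecutive ones $u,v$ satisfy $\varphi(\rho(u))\ge\theta>\varphi(\rho(v))$. Then $uv$ is a link that survives $X^*$. Its anchors $a,b$ satisfy $d(a,b)>0$, and both $\varphi(a)$ and $\varphi(b)$ are within $d(a,b)$ of $\theta$.

If $uv$ is long, then its anchors lie in active cells of its scale, contradicting the choice of $X^*$. If $uv$ is short, then one anchor, say $a$, has $4\omega(a)\ge d(a,b)>0$. Then $a\in X_0$, so $u$ or $v$ lies in $N[X^*]$, which is again a contradiction.
\end{clmproof}

We now round the weights. Apply Claim~\ref{clm:LP} to every demand, regarding the links and tests of different demands as distinct. Since $st$ passes no test, we give it weight $0$. All weights are then at most $1$.

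Sample each link independently, with probability equal to its weight. By the Chernoff bound, and since $2^K2^{-6K}+K2^{3K^2}e^{-K^6/8}<1$, there is a set $\mathcal M$ of links such that each $b\in B$ is an anchor of at most $6K$ links in $\mathcal M$, and each test is passed by at least $K^6/2$ links in $\mathcal M$.

Next, let each $b\in B$ that is an anchor of a link in $\mathcal M$ choose one such link, uniformly and independently. A link is \emph{kept} if it is chosen by all its anchors in $B$, which has probability at least $1/(36K^2)$. For each test we can greedily find at least $K^5/24$ links in $\mathcal M$ that pass it and have no common anchors in $B$. These are kept independently, so the probability that none is kept is at most $e^{-K^3/864}\le e^{-4K^2}$. As there are at most $K2^{3K^2}$ tests, we can fix the choices so that every test is passed by a kept link.

Let $Z$ be the set of vertices of $N(B)$ that belong to kept links. Each $b\in B$ is an anchor of at most one kept link, so $\rho$ is injective on $Z$. Let $G'=G-(N(B)\setminus Z)$, fix a demand, and let $X\subseteq V(G')$ with $|X|\le K$. Let $A$ be the set of vertices of $B^+$ reachable from $s$ in $G^+[V(G')\cup\{s,t\}]-N[X]$. Suppose that $t\notin A$. Then $st$ does not survive $X$, and $(X,A)$ is a test. A kept link that passes this test yields a walk between its anchors in the same graph, although exactly one anchor is in $A$. This contradiction shows that $t\in A$. Hence the demand is $K$-wide in $G'$.
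\end{proof}

A set $L\subseteq V(G)$ is \emph{thin} in $G$ if every vertex of $N[L]$ has degree at most $15$ in $G$. Two applications of Lemma~\ref{lem:prune} let us enlarge a thin set without increasing this bound.

\begin{lem}\label{lem:thin}
Let $K\ge2^{12}$ be an integer, let $G$ be a graph with at most $2^K$ vertices, and let $\mathcal D$ be a set of at most $K$ demands, each $K^{100}$-wide in $G$. Let $L$ be thin in $G$. Let $P$ be the vertex set of a union of geodesics of $G-L$, at most one in each component, and suppose that $G[L\cup P]$ has at most $K$ components. Then $G$ has an induced subgraph that contains $L\cup P$, in which $L\cup P$ is thin and every demand in $\mathcal D$ is $K$-wide.
\end{lem}

\begin{proof}
Here $N[L]$ refers to $G$. For $v\notin L$, at most $2i+1$ vertices of $P$ are within distance $i$ of $v$ in $G-L$, since they lie on a single geodesic. In particular, a vertex outside $N[L]$ has at most $3$ neighbors in $L\cup P$. A vertex of $N[L]$ has at most $15$ neighbors in total.

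Apply Lemma~\ref{lem:prune} with $K^{10}$ in place of $K$, with $B=L\cup P$, and with a map $\rho_1$ that takes a value in $P$ whenever possible. We obtain an induced subgraph $G_1$ in which the demands are $K^{10}$-wide. Let $Z$ be the set of vertices of $G_1-(L\cup P)$ with a neighbor in $P$. Since $\rho_1$ maps $Z$ injectively into $P$, for each $v\notin L$ at most $2i+3$ vertices of $Z$ are within distance $i$ of $v$ in $G-L$. Thus a vertex outside $N[L]$ has at most $3+5$ neighbors in $L\cup P\cup Z$.

Apply Lemma~\ref{lem:prune} again, to $G_1$ with parameter $K$, with $B=L\cup P\cup Z$, and with a map $\rho_2$ that takes a value in $Z$ whenever possible. We obtain an induced subgraph $G_2$ in which the demands are $K$-wide.

It remains to bound the degree in $G_2$ of a vertex $v\in(P\cup Z)\setminus N[L]$. It has at most $8$ neighbors in $L\cup P\cup Z$. If $y$ is any other neighbor, then $v\in Z$, and so $\rho_2(y)$ is a vertex of $Z$ within distance $2$ of $v$ in $G-L$. By injectivity there are at most $7$ such neighbors $y$. Hence $v$ has degree at most $15$.
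\end{proof}

The following statement is the common source of our theorems.

\begin{thm}\label{thm:sparsify}
Let $q,w,K$ be positive integers with $K\ge\max\{2^{12},qw^2+1\}$, and let $k=K^{100^{qw+1}}$. Let $G$ be a graph with at most $2^K$ vertices, let $P_0$ be a geodesic of $G$, and let $\mathcal D$ be a set of $q$ demands, each $k$-wide in $G$. Then there exists $L\subseteq V(G)$ containing $V(P_0)$ such that $G[L]$ has maximum degree at most $15$ and has $w$ disjoint $(S,T)$-paths for each $(S,T)\in\mathcal D$.
\end{thm}

\begin{proof}
We maintain an induced subgraph $W$ of $G$, which only shrinks, and a set $L$ that is thin in $W$, which only grows. After round $i$, where $0\le i\le qw$, every demand is $K^{100^{qw-i}}$-wide in $W$, and $W[L]$ has at most $1+iw\le K$ components. Round $0$ is an application of Lemma~\ref{lem:thin} with $L=\emptyset$ and $P=V(P_0)$.

Each later round takes a demand $(S,T)$ for which $W[L]$ has $j<w$ disjoint $(S,T)$-paths, and increases $j$ by one. Let $\Gamma$ be obtained from $W$ by contracting each component of $W-L$ to a vertex, and let $S'$ and $T'$ be the images of $S$ and $T$. Suppose that a set $Y$ of at most $j$ vertices meets all $(S',T')$-paths in $\Gamma$. It meets each of the $j$ paths in $W[L]$, so $Y\subseteq L$. Then $Y$ meets every $(S,T)$-path in $W$, although $(S,T)$ is $w$-wide. By Menger's theorem, $\Gamma$ therefore has $j+1$ disjoint $(S',T')$-paths.

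Lift these paths to $W$ by replacing each contracted vertex with a geodesic of the corresponding component, between suitable entry and exit vertices. Each component is used at most once. Let $P$ be the set of vertices on these geodesics. Then $W[L\cup P]$ has $j+1$ disjoint $(S,T)$-paths, and has at most $w$ more components than $W[L]$. We finish round $i$ by applying Lemma~\ref{lem:thin} with parameter $K^{100^{qw-i}}$ and replacing $L$ by $L\cup P$.

After at most $qw$ rounds, $L$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Menger}]
Let $w$ be given by Theorem~\ref{thm:bdMenger} for $k$ and $\Delta=15$, and let $K=\max\{2^{12},w^2+1,\lceil\log n\rceil\}$. If $(S,T)$ is not $K^{100^{w+1}}$-wide, then we have the required set $X$. Otherwise, apply Theorem~\ref{thm:sparsify} with $q=1$ and any geodesic $P_0$, and then apply Theorem~\ref{thm:bdMenger} to $G[L]$.
\end{proof}

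We turn to balanced separators. From now on a \emph{weighted graph} has nonnegative vertex weights with sum at most $1$, and induced subgraphs inherit these weights. For a weighted graph $W$ and $X\subseteq V(W)$, let $\beta_W(X)$ be the vertex set of the component of $W-N[X]$ of weight greater than $1/2$, and let $\beta_W(X)=\emptyset$ if there is none. We omit the subscript when $W$ is clear. Every connected set of weight greater than $1/2$ that avoids $N[X]$ lies in $\beta(X)$. In particular, $X\subseteq X'$ implies $\beta(X')\subseteq\beta(X)$.

\begin{lem}\label{lem:geodesic}
For every planar graph $H$ there exists an integer $c_1\ge1$ such that the following holds for all integers $K\ge c_1$. Let $W$ be a weighted graph with at most $2^K$ vertices and without $H$ as an induced minor, and let $P$ be a geodesic of $W$. Then there exists $Y\subseteq V(W)$ with $|Y|\le K^{c_1}$ and $N[V(P)]\cap\beta(Y)=\emptyset$.
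\end{lem}

\begin{proof}
By Theorem~\ref{thm:korhonen}, choose $w$ such that every graph of maximum degree at most $15$ and treewidth at least $w-1$ has $H$ as an induced minor. Let $q=\binom{2w}2$ and $k=K^{100^{qw+1}}$. For $c_1$ large enough, we have $K\ge\max\{2^{12},qw^2+1\}$ and $2w(4k+1)\le K^{c_1}$.

For $U\subseteq V(P)$, let $\kappa(U)$ be the least size of a set $Y$ with $N[U]\cap\beta(Y)=\emptyset$. Then $\kappa$ is subadditive and is at most $1$ on single vertices. Suppose that $\kappa(V(P))>2w(4k+1)$. Repeatedly remove from $P$ the shortest initial subpath with $\kappa>4k$. Each such subpath has $\kappa\le4k+1$, so we obtain $2w$ disjoint subpaths, with vertex sets $B_1,\dots,B_{2w}$.

We show that each $(B_i,B_j)$ is $k$-wide. Let $|X|\le k$, and let $X'=X\cup(N[X]\cap V(P))$. Since $P$ is a geodesic, $|X'|\le4k$. So for each $i$ there exists $p_i\in B_i$ such that $N[p_i]$ meets $\beta(X')$. Then $p_i\notin X'$, and hence $p_i\notin N[X]$. Thus $\beta(X')\cup\{p_i,p_j\}$ is connected and avoids $N[X]$, as needed.

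Apply Theorem~\ref{thm:sparsify} to $P$ and these $q$ demands, and let $L$ be the resulting set. For every $Y\subseteq L$ with $|Y|<w$, all sets $B_i$ that avoid $Y$ lie in a single component $C_Y$ of $W[L]-Y$. Any two of the graphs $C_Y$ contain a common $B_i$. By the bramble bound, $W[L]$ has treewidth at least $w-1$. So it has $H$ as an induced minor, a contradiction.
\end{proof}

The next two lemmas produce branch sets. The first adapts to neighborhoods the familiar argument that grows a connected set until its boundary is well linked; compare~\cite{DJGT}.

\begin{lem}\label{lem:core}
Let $b\ge1$ be an integer, and let $W$ be a weighted graph with $\beta(X)\ne\emptyset$ whenever $|X|\le3b$. Then there are a non-empty connected set $Q$ and a set $Z$ with $|Z|\le2b$ such that $N[Q]\cap\beta(Z)=\emptyset$, and $B_W(Q,2)$ meets $\beta(Z\cup Y)$ whenever $|Y|\le b$.
\end{lem}

\begin{proof}
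Call a triple $(Q,Z_1,Z_2)$ \emph{good} if $Q$ is a non-empty connected subset of $\beta(\emptyset)$, $Z_1\subseteq Q$, $|Z_1|\le b$, $|Z_2|\le b$, and $N[Q]\cap\beta(Z_1\cup Z_2)=\emptyset$. For any $v\in\beta(\emptyset)$, the triple $(\{v\},\{v\},\emptyset)$ is good. Choose a good triple with $|Q|$ maximum and, subject to this, with $|Z_2|$ minimum. Let $Z=Z_1\cup Z_2$.

Every $x\in N(Q)$ has a neighbor in $\beta(Z)$, since otherwise it could be added to $Q$. As $x\notin\beta(Z)$, it follows that $x\in N[Z]$. Thus $N(Q)\subseteq N[Z_1\cup Z_2']$, where $Z_2'=Z_2\cap B_W(Q,2)$. The connected set $\beta(Z_1\cup Z_2')$ avoids $N(Q)$ and contains $\beta(Z)$, so it also avoids $Q$. By minimality, $Z_2=Z_2'$. Hence $Q^+=N[Q]\cup Z_2$ is a connected subset of $\beta(\emptyset)$. It is larger than $Q$, because $\beta(\emptyset)$ is connected and properly contains $Q$.

Suppose that $C=\beta(Z\cup Y)$ avoids $B_W(Q,2)$ for some $Y$ with $|Y|\le b$. Then no vertex of $N[Z_1]$ has a neighbor in $C$, so $C=\beta(Z_2\cup Y)$. Moreover, $C$ avoids $N[Q^+]=B_W(Q,2)\cup N[Z_2]$. Thus $(Q^+,Z_2,Y)$ is good, contradicting the choice of $Q$.
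\end{proof}

The proof of the next lemma uses two known devices. One is a potential that counts surviving tuples of vertices, as in quasi-polynomial branching algorithms~\cite{PPR}. The other is the double sampling of Vapnik and Chervonenkis~\cite{VC}.

\begin{lem}\label{lem:ports}
Let $r\ge K\ge2^{12}$ be integers. Let $W$ be a weighted graph with at most $2^K$ vertices and with $\beta_W(X)\ne\emptyset$ whenever $|X|\le r^4$. Then there are a non-empty connected set $Q\subseteq V(W)$, an induced subgraph $W'$ of $W-N[Q]$, and sets $S\subseteq V(W')$ and $F\subseteq V(W)$ such that
\begin{enumerate}[label=\textup{(\roman*)},noitemsep]
\item each $y\in S$ has a neighbor $x(y)\in N(Q)$ whose only neighbor in $W'$ is $y$;\label{p:private}
\item $|F|\le r^4$ and $\beta_W(F)\subseteq V(W')$;\label{p:F}
\item $S$ meets $\beta_{W'}(X)$ for every $X\subseteq V(W')$ with $|X|\le r$.\label{p:wide}
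\end{enumerate}
\end{lem}

\begin{proof}
Write $\beta=\beta_W$. Let $M=4r^2$ and $b=99r^3$, and take $Q$ and $Z$ from Lemma~\ref{lem:core}. An \emph{exit} is a pair $(x,y)$ of adjacent vertices with $x\in N(Q)$. It is \emph{open} for a set $X$ if $y\in\beta(Z\cup X)$ and $y$ has a neighbor in $\beta(Z\cup X\cup\{x\})$. An exit that is open for $X$ is open for every subset of $X$.

If $|X|\le b$, then some exit is open for $X$. Indeed, by Lemma~\ref{lem:core}, some $x\in N(Q)$ has a neighbor in $\beta(Z\cup X)$. So $\beta(Z\cup X\cup\{x\})$ is a non-empty proper subset of the connected set $\beta(Z\cup X)$, and has a neighbor $y$ in the rest of that set. Then $y\in N[x]$, and $y\ne x$ since $x\notin\beta(Z)$.

Start with $X^*=\emptyset$. As long as adding at most $r+2M\le9r^2$ vertices to $X^*$ closes more than an eighth of the exits open for $X^*$, add such vertices. There are at most $4^K$ exits and $4^K(7/8)^{11K}<1$. By the previous paragraph, the process therefore stops within $11K$ steps, with $|X^*|\le b$. Let $\mathcal E\ne\emptyset$ be the set of exits open for the final set $X^*$. Then
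\begin{equation}\label{eq:stable}
\text{if $|Y|\le r+2M$, at most $|\mathcal E|/8$ exits in $\mathcal E$ are not open for $X^*\cup Y$.}
\end{equation}

\begin{clm}\label{clm:exits}
There are exits $(x_1,y_1),\dots,(x_M,y_M)\in\mathcal E$ such that for every $X$ with $|X|\le r$, some $(x_i,y_i)$ is open for $X^*\cup X\cup\{x_j:j\ne i\}$.
\end{clm}

\begin{clmproof}
Suppose not, and for each sequence $\sigma\in\mathcal E^M$ fix a set $X(\sigma)$ for which the statement fails. Choose exits $e_{i,a}=(x_{i,a},y_{i,a})$, for $i\in[M]$ and $a\in\{0,1\}$, uniformly and independently from $\mathcal E$. For $f\in\{0,1\}^M$, let $X_f=X(e_{1,f(1)},\dots,e_{M,f(M)})$. Say that $i$ is \emph{free} for $f$ if there exists $g\in\{0,1\}^M$ with $X_g=X_f$ and $g(i)\ne f(i)$.

If fewer than $M/2$ indices are free for $f$, then at most $2^{M/2}$ vectors $g$ satisfy $X_g=X_f$. There are at most $(2^K+1)^r\le2^{M/2-1}$ possible sets $X_f$. So at least half of all vectors $f$ have at least $M/2$ free indices. Choose $f$ and $i$ uniformly and independently of each other and of the exits. Then $i$ is free for $f$ with probability at least $1/4$.

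Let $Y=X_f\cup\{x_{j,a}:j\ne i,\ a\in\{0,1\}\}$. If $i$ is free for $f$, as witnessed by $g$, then the choice of $X_g$ implies that $e_{i,1-f(i)}$ is not open for $X^*\cup Y$. However, given $f$ and $i$, the exit $e_{i,1-f(i)}$ is independent of $Y$. By~\eqref{eq:stable}, it fails to be open for $X^*\cup Y$ with probability at most $1/8$, a contradiction.
\end{clmproof}

Take exits as in Claim~\ref{clm:exits}. Let $F=Z\cup X^*\cup\{x_1,\dots,x_M\}$. Let $S$ be the set of those $y_i$ for which $(x_i,y_i)$ is open for $X^*\cup\{x_j:j\ne i\}$, and put $x(y_i)=x_i$ for these indices. Let $W'=W[\beta(F)\cup S]$. Then $V(W')\subseteq\beta(Z)$, so $W'$ avoids $N[Q]$.

The vertex $x_i$ has no neighbor in $\beta(F)$, and is not adjacent to any $y_j$ that was put in $S$ by an index $j\ne i$. This gives~\ref{p:private}. Since $|F|\le3b+M\le r^4$, we have~\ref{p:F}. Finally, given $X$ as in~\ref{p:wide}, Claim~\ref{clm:exits} provides a vertex $y_i\in S\setminus N[X]$ with a neighbor in $\beta(F\cup X)$. As $\beta(F\cup X)\subseteq\beta_{W'}(X)$, we get $y_i\in\beta_{W'}(X)$.
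\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GL}]
Let $G$ be the given graph. We may assume that its total weight is $1$. Let $V(H)=[h]$ and $E(H)=\{e_1,\dots,e_m\}$. Take $c_1$ from Lemma~\ref{lem:geodesic}, and put
\[
K=\max\{2^{12},c_1,m,\lceil\log n\rceil\},\qquad r_h=K^{c_1+1},\qquad r_{i-1}=r_i^5\quad\text{for }i\in[h].
\]
Then $r_0\le c(\log n)^c$ for some $c$ depending only on $H$. Suppose for a contradiction that $\beta_G(X)\ne\emptyset$ whenever $|X|\le r_0$.

Let $W_0=G$. For $i=1,\dots,h$, apply Lemma~\ref{lem:ports} to $W_{i-1}$ and $r_i$. This gives $Q_i$, $W_i$, $S_i$, $F_i$, and vertices $x_i(y)$ for $y\in S_i$. For $i>1$, the hypothesis of the lemma holds by~\ref{p:wide} from the previous step.

\begin{clm}\label{clm:persist}
If $1\le i\le j\le h$, then $S_i$ meets $\beta_{W_j}(X)$ for every $X\subseteq V(W_j)$ with $|X|\le r_j$.
\end{clm}

\begin{clmproof}
We use induction on $j$. The case $j=i$ is~\ref{p:wide}. For $j>i$ we have $|X\cup F_j|\le r_{j-1}$, so $S_i$ meets $\beta_{W_{j-1}}(X\cup F_j)$. By~\ref{p:F}, this set lies in $W_j$, and hence in $\beta_{W_j}(X)$.
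\end{clmproof}

We now work in $W_h$ and write $\beta=\beta_{W_h}$. Let $X_0=\emptyset$. For $j=1,\dots,m$, suppose that $X_{j-1}$ has been chosen with $|X_{j-1}|\le(j-1)K^{c_1}\le r_h$, and let $e_j=ii'$ with $i<i'$. By Claim~\ref{clm:persist}, the connected graph $W_h[\beta(X_{j-1})]$ has a geodesic $R_j$ from a vertex $y_{i,j}\in S_i$ to a vertex $y_{i',j}\in S_{i'}$. Apply Lemma~\ref{lem:geodesic} to this graph and $R_j$, and add the resulting set $Y$ to $X_{j-1}$ to form $X_j$. Then $R_j$ is anticomplete to $\beta(X_j)$. It follows that $R_1,\dots,R_m$ are pairwise anticomplete.

For $i\in[h]$, let
\[
V_i=Q_i\cup\{x_i(y_{i,j}):e_j\text{ is incident with }i\}.
\]
This is a connected subset of $V(W_{i-1})\setminus V(W_i)$. By~\ref{p:private}, its neighbors in $W_i$ are exactly the vertices $y_{i,j}$, all of which lie in $W_h$. Hence $V_1,\dots,V_h$ are pairwise anticomplete, and $V_i$ has a neighbor on $R_j$ if and only if $e_j$ is incident with $i$. For each $e_j=ii'$ with $i<i'$, add $V(R_j)$ to $V_i$. Contracting the resulting $h$ sets and deleting all other vertices yields $H$, a contradiction.
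\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:td}]
Let $G$ be the given graph, and let $s$ be the bound from Theorem~\ref{thm:GL} for $n$ vertices. Let $\mathcal C_0$ be the set of components of $G$. For each $C\in\mathcal C_i$, choose $X_C\subseteq V(C)$ with $|X_C|\le s$ such that every component of $C-N[X_C]$ has at most $|V(C)|/2$ vertices. These components are the \emph{children} of $C$, and $\mathcal C_{i+1}$ is the set of all children of members of $\mathcal C_i$. Then $\mathcal C_i=\emptyset$ for $i>\log n$.

The sets $V(C)\cap N[X_C]$ partition $V(G)$, and an edge can join two of them only if one of the two graphs $C$ is an ancestor of the other. Give $C$ the bag $\bigcup_{C'}(V(C')\cap N[X_{C'}])$, where $C'$ ranges over $C$ and its ancestors. After joining the roots by a path, we have a tree-decomposition with each bag covered by at most $s(1+\log n)$ closed neighborhoods.
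\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EP}]
Suppose that the planar graph $kH$ is not an induced minor of $G$. Define $s$, $\mathcal C_i$, and $X_C$ as in the previous proof, with $kH$ in place of $H$. Let $H_1,\dots,H_p$ be the components of $H$, and let $\mathcal C_i^a$ be the set of members of $\mathcal C_i$ that have $H_a$ as an induced minor.

First suppose that for each $a\in[p]$ there exists $i_a$ with $|\mathcal C_{i_a}^a|\ge kp$. Consider the indices $a$ in non-increasing order of $i_a$. For each, select $k$ members of $\mathcal C_{i_a}^a$ that contain no previously selected graph. This is possible because each of the at most $k(p-1)$ earlier selections lies in just one member of $\mathcal C_{i_a}$. The selected graphs are pairwise anticomplete, so $kH$ is an induced minor of $G$, a contradiction.

Hence there exists $a$ with $|\mathcal C_i^a|<kp$ for all $i$. Let $X$ be the union of the sets $X_C$ over all $i$ and all $C\in\mathcal C_i^a$. Then $|X|\le kps(1+\log n)$. An induced minor model of $H_a$ that avoids $N[X]$ is connected, so by induction it lies in a member of $\mathcal C_i^a$ for every $i$. This is impossible for $i>\log n$. Therefore $G-N[X]$ has neither $H_a$ nor $H$ as an induced minor.
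\end{proof}

\end{document}
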